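\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tan}{\operatorname{Tan}}
\newcommand{\dist}{\operatorname{dist}}

\title{\bf Embedded Curves under Gage's Area-preserving Flow:\\
A Grayson Theorem through Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\noindent{\bf Abstract}
We prove a Grayson type theorem for Gage's area-preserving flow with no condition on the shape of the initial curve. Every smooth embedded closed curve generates a global solution which has only finitely many singular times, loses no length at these times, and converges exponentially to one circle. Between singular times the evolving domain is a disc or an annulus.

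\section{Introduction}

Let $X:S^1\to\R^2$ be a smooth embedded closed curve of length $L$, with arc length $s$, unit tangent $T$, inward unit normal $N$ and curvature $\kappa=\langle T_s,N\rangle$. Gage's {\bf area-preserving flow (GAPF)} is the Cauchy problem
\begin{equation}\label{gapf}
X_t=\Big(\kappa-\frac{2\pi}{L}\Big)N,\qquad X(\cdot,0)=X_0 .
\end{equation}
Gage \cite{Gage} proved that convex curves converge to circles under this flow. For the {\bf curve shortening flow (CSF)} $X_t=\kappa N$, Grayson \cite{Grayson} showed that every embedded curve becomes convex, and so shrinks to a round point \cite{GH}. The literal analogue for GAPF is false. The curve may run into itself \cite{Gage,MS}, and Mayer's computations \cite{Mayer} indicate that its curvature may blow up afterwards.

Work on \eqref{gapf} has therefore looked for initial curves that avoid singularities. Gao and Pan \cite{GP} treated centrosymmetric star-shaped curves. Dittberner \cite{Dit} proved global existence and convergence when every subarc has total curvature at least $-\pi$, and showed that embeddedness can be lost below this value. Gao, Zhang and Zhang \cite{GZZ} deduced the same conclusion for all star-shaped curves. Solutions that happen to be global are known to converge \cite{GP,Miura}.

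Here we ask what becomes of an arbitrary embedded curve. When two arcs collide, the enclosed domain should merge with itself. For a domain $D$ with several boundary curves, of total length $L$ and Euler characteristic $\chi$, the area-preserving flow reads
\begin{equation}\label{apf}
X_t=(\kappa-\bar\kappa)N,\qquad \bar\kappa=\frac1L\int_{\partial D}\kappa\,ds=\frac{2\pi\chi}{L},
\end{equation}
where $N$ points into $D$. This is GAPF if $D$ is a topological disc, and it is the CSF of both boundary curves if $D$ is an annulus. Our main result says that these two cases are enough.

\begin{theorem}\label{main}
Let $X_0$ be a smooth embedded closed curve of length $L_0$, bounding a domain $D_0$ of area $A$. There are bounded open sets $D_t$, $t\ge0$, and finitely many times (possibly none)
\[
0<\omega_1<\dots<\omega_n\le \frac{L_0^2-4\pi A}{8\pi^2}
\]
with the following properties.
\begin{enumerate}
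\item[(i)] On each time interval that contains no $\omega_i$, the boundary $\partial D_t$ is a smooth embedded solution of \eqref{apf}, and $D_t$ is a disc or an annulus.
\item[(ii)] The map $t\mapsto D_t$ is continuous in $L^1$ and $|D_t|=A$. The perimeter $L(t)$ is continuous, and
\[
L(t)+\int_0^t\!\int_{\partial D_{t'}}(\kappa-\bar\kappa)^2\,ds\,dt'=L_0\qquad\text{for all }t\ge0 .
\]
\item[(iii)] After the last $\omega_i$ the boundary is a single curve moving by GAPF. It becomes convex in finite time and converges smoothly and exponentially to a circle of area $A$.
\end{enumerate}
\end{theorem}

The proof also describes the first singularity.

\begin{theorem}\label{first}
Suppose that the maximal interval $[0,\omega)$ on which a solution of \eqref{gapf} is smooth and embedded is finite. Then $\kappa$ is bounded from above. As $t\uparrow\omega$ the curves converge, together with their lengths, to a closed curve that is smooth and simple except at finitely many points. At each of these points either two arcs touch from the outside, or there is a cusp pointing into the domain. In both cases the two arcs have finite order of contact.
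\end{theorem}

The proof has three parts. First, a chord-arc inequality for chords \emph{inside} the curve survives all singular times. It gives an interior disc of fixed radius at every boundary point, so only thin exterior channels can degenerate. The computation follows Huisken \cite{Huisken} and Andrews--Bryan \cite{AB}, and the favourable sign of the nonlocal term for such chords appears in \cite{Dit}. Second, we restart the flow from the singular curve. A collision creates a hole, and while the hole exists we have $\bar\kappa=0$, so no further collision occurs.

The third part is to exclude infinitely many collisions in finite time, with smaller and smaller holes cut from the end of one channel. For immersed curves under the CSF, finiteness of the singular times comes from counting intersections \cite{Ang91,Oaks}. That method is not available here, because the two sides of a channel solve equations with opposite forcing terms. We show instead that the tip of the channel moves so fast that it hardly influences the region ahead of it. The width of the channel then behaves like an analytic function up to the tip, and it vanishes there to finite order (Proposition \ref{order}). Holomorphic extension of the difference of two graphs is also used, in a different way, in the recent proof by Angenent, Sesum and Sun \cite{ASS} that the CSF forms no hairs.

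The closest results for general initial data concern flat flows, which Mugnai, Seis and Spadaro \cite{MSS} construct by minimizing movements. Julin, Morini, Ponsiglione and Spadaro \cite{JMPS} proved that a planar flat flow converges exponentially to a union of equal discs. Arya, Jeon and Julin \cite{AJJ} proved that it is smooth for large times if the limit is a single disc. These results allow rough data, but they do not describe the flow at finite times, and they leave open the number of limiting discs.

\begin{remark}
We do not claim that $D_t$ is unique or that it is a flat flow. Our construction involves a choice when several collisions are simultaneous, and Theorem \ref{main} holds for every choice.
\end{remark}

Section 2 collects estimates for graphs and for sets of positive reach, and proves the chord-arc inequality. Section 3 constructs the solution and shows that singular times do not accumulate. Section 4 bounds the last singular time and finishes the proof.

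\section{Preparation}

We describe a Jordan curve $\Gamma$ by the closed set $K$ outside it. We write $\Omega=\R^2\setminus K$, and $N$ always points into $\Omega$. The curves move by
\begin{equation}\label{flow}
X_t=(\kappa-\lambda(t))N,\qquad 0\le\lambda\le\Lambda,
\end{equation}
where $\lambda=2\pi/L$ or $\lambda=0$. To treat holes we also allow $K$ to be the closed region inside $\Gamma$, and then we always take $\lambda=0$. The length is nonincreasing, and the enclosed area changes at the rate $\lambda L-2\pi$. We write $K^\eta$ for the closed $\eta$-neighbourhood of $K$. Convergence of sets means Hausdorff convergence. The positive constants $c$ and $C$ may change from line to line.

\subsection{Graphs}

For a graph $y=y(x,t)$ the flow \eqref{flow} becomes
\begin{equation}\label{graph}
y_t=(\arctan y_x)_x\pm\lambda(t)\sqrt{1+y_x^2},
\end{equation}
with the sign $+$ if $\Omega$ lies below the graph. We allow $\lambda$ to be merely bounded and measurable. Since $\lambda$ does not depend on $x$, a bound for $y_x$ gives interior bounds for all $x$-derivatives. Lipschitz data on $\R$ have a global solution whose Lipschitz constant does not increase. See \cite{Lieb} for the parabolic theory used here and below.

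\begin{lemma}\label{graphs}
There are absolute constants $\eps_0,c_0\in(0,1)$ such that the following holds whenever $\Lambda R\le\eps_0$. Put $I=(x_0-R,x_0+R)$.
\begin{enumerate}
\item[(a)] If $y$ solves \eqref{graph} on $I\times(t_0-R^2,t_0]$ with $|y_x|\le\eps_0$, then $y(\cdot,t_0)$ extends holomorphically to $\{|z-x_0|<c_0R\}$, and $|y(z,t_0)-y(x_0,t_0)|\le R$ there.
\item[(b)] If $y$ and $\tilde y$ solve the same equation \eqref{graph} on $I\times[t_0,t_0+\sigma]$, where $\sigma\le R^2$, have slopes at most $\eps_0$, and agree at $t_0$, then $|y-\tilde y|(x_0,t)\le CR\exp(-c_0R^2/\sigma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale so that $R=1$ and $x_0=t_0=0$. Then $\lambda\le\eps_0$.

(a) We use the parameter trick of Angenent \cite{Ang90}, localized as in \cite{EPS}. Assume $y(0,0)=0$ and let $S=(-\frac12,\frac12)\times(-\frac14,0)$. Interior estimates bound $y$ by $C\eps_0$ in $W=W^{2,1}_4(S)$, and this norm controls $\sup|y|+\sup|y_x|$. Fix a smooth function $\varphi$ that vanishes near the parabolic boundary of $S$ and has $\varphi(0,0)=1$. For small real $\zeta$, the function $Y(x,t)=y(x+\zeta\varphi,t)$ equals $y$ on the parabolic boundary. With $J=1+\zeta\varphi_x$ it satisfies
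\[
Y_t-Y_{xx}=\Big(\frac1{J^2+Y_x^2}-1\Big)Y_{xx}-\frac{\zeta\varphi_{xx}Y_x}{J(J^2+Y_x^2)}+\frac{\zeta\varphi_tY_x}{J}\pm\lambda\sqrt{1+\frac{Y_x^2}{J^2}}.
\]
The right side is a holomorphic map of complex $(\zeta,Y)$ into $L^4(S)$. For $|\zeta|<c_0$ and $\|Y\|_W\le C\eps_0$, its Lipschitz constant in $Y$ is $O(c_0+\eps_0)$. By the contraction principle this boundary value problem has a unique solution $Y^\zeta$ with $\|Y^\zeta\|_W\le C\eps_0$, and $Y^\zeta$ is holomorphic in $\zeta$. So $\zeta\mapsto Y^\zeta(0,0)$ is the required extension.

(b) The difference $\phi=y-\tilde y$ is bounded by $C$. It solves $\phi_t=(p\phi_x)_x+q\phi_x$ with $\frac12\le p\le1$ and $|q|\le1$. For $\gamma\ge1$ put $\psi=(e^{-\gamma|x|}-e^{-\gamma})_+$. Then
\[
\frac d{dt}\int\phi^2\psi^2\le C\int\phi^2(\psi^2+\psi_x^2)\le C\gamma^2\int\phi^2\psi^2+C\gamma^2e^{-2\gamma}.
\]
Hence $\int_{|x|<1/2}\phi^2\le C\exp(C\gamma^2\sigma-\gamma)$. We may assume that $\sigma$ is small and take $\gamma=1/(2C\sigma)$. Since $\phi$ is Lipschitz in $x$, the pointwise bound follows.
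\end{proof}

From now on we fix $\eps=\min\{1/200,\ \eps_0/11\}$.

\subsection{Sets of positive reach}

A closed set $K$ has {\bf reach} at least $r$ if every point at distance less than $r$ from $K$ has a unique nearest point in $K$. We use the following facts of Federer \cite[Section 4]{Fed}. The reach is at least $r$ if and only if
\begin{equation}\label{tan}
\dist\big(P'-P,\Tan(K,P)\big)\le\frac{|P'-P|^2}{2r}\qquad\text{for all }P,P'\in K .
\end{equation}
In this case the tangent cones are convex. The unit normals at $P$, that is, the unit vectors of the dual cone, are exactly the unit vectors $n$ with
\begin{equation}\label{ball}
\langle P'-P,n\rangle\le\frac{|P'-P|^2}{2r}\qquad\text{for all }P'\in K .
\end{equation}
The nearest point projection has Lipschitz constant $r/(r-\eta)$ on $K^\eta$ for $\eta<r$. The class of sets of reach at least $r$ is closed under convergence.

Inequality \eqref{ball} says that a disc of radius $r$ touches $K$ at $P$ from inside $\Omega$. In particular $\kappa\le1/r$. It also shows that, along a convergent sequence in this class, limits of unit normals are unit normals, the boundaries converge, and compact subsets of the interior of the limit eventually lie in the sets.

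Let $K$ be connected and not a point. We call a boundary point {\bf thick} if its tangent cone has interior points, and {\bf thin} otherwise. A thin point is a {\bf contact point} if the cone is a line, and a {\bf cusp} if it is a half-line. At a thin point we use coordinates centred at that point, in which the cone is the $x$-axis or its nonnegative half. We write $Q=[-\rho,\rho]^2$ and $N=(N_1,N_2)$.

\begin{lemma}\label{local}
Let $K_*$ be connected, not a point, and of reach at least $r$. Let $z\in\partial K_*$, and let $\rho\le\eps r$ be small enough. The following holds for every $K$ of reach at least $r$, with smooth boundary $\Gamma$, that is close enough to $K_*$.
\begin{enumerate}
\item[(a)] If $z$ is thick, then in a fixed rectangle around $z$ the curve $\Gamma$ is a single graph, with Lipschitz constant independent of $K$.
\item[(b)] If $z$ is a contact point, then $K\cap Q=\{u(x)\le y\le v(x)\}$, where $u<v$ have slopes at most $11\eps$.
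\item[(c)] If $z$ is a cusp, let $a$ be the least abscissa in $K\cap Q$, and let $b$ be the largest abscissa of a point of $\Gamma\cap Q$ with $N_1\le-10\eps$. Then $-\rho<a\le b\le\rho/2$, and over $(b,\rho]$ the set $K\cap Q$ is as in (b). Put $w=v-u$ and $w_b=w(b+)$. The part of $K\cap Q$ in $\{x\le b\}$ has diameter at most $Cw_b$, and
\begin{equation}\label{cap}
b-a\le w_b/\eps .
\end{equation}
\end{enumerate}
In (b) and (c) we have $K\cap Q\subset\{|y|\le\eps\rho\}$, $v_{xx}\le2/r$ and $u_{xx}\ge-2/r$. Moreover all unit normals at points of $Q$ satisfy $n_1\le\eps$, even if $K$ is not smooth.
\end{lemma}

\begin{proof}
(a) Take $e$ in the interior of the tangent cone. Since limits of normals are normals, $\langle N,e\rangle\le-c$ near $z$. Lines parallel to $e$ therefore cross $\Gamma$ transversally, always in the same direction, and so at most once. The claim follows because $\Gamma$ has a point close to $z$.

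At a thin point, \eqref{tan} gives $K\cap Q\subset\{|y|\le\eps\rho\}$. Since limits of normals are normals, $n_1\le\eps$ in $Q$, and $|n_1|\le\eps$ in case (b). Suppose that $|N_1|\le10\eps$ over an interval of abscissae. There $\Gamma\cap Q$ consists of graphs of slope at most $11\eps$. By \eqref{ball}, no vertical segment of $\Omega$ joins two of them. So there are exactly two graphs, unless there are none. This proves (b). The bounds on second derivatives follow from $\kappa\le1/r$.

(c) The set $K$ avoids the left side of $Q$. It meets the right side, since otherwise its rightmost point in $Q$ would have $N_1=1$. Its leftmost point has $N_1=-1$, so $a\le b$. Taking $P'$ close to the origin in \eqref{ball} gives $N_1>-10\eps$ for $x\ge\rho/2$. So $b\le\rho/2$, and we have two graphs over $(b,\rho]$.

Let $P'=(b-\delta,y)\in K\cap Q$ with $\delta\ge0$. Apply \eqref{ball} at the left endpoints of the two graphs. As $N_1\le\eps$ and $\rho\le\eps r$, we get
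\[
u(b+)-3\eps\delta\le y\le v(b+)+3\eps\delta .
\]
Now apply \eqref{ball} at a point with abscissa $b$ and $N_1\le-10\eps$. This gives $10\eps\delta\le1.1(w_b+3\eps\delta)+\eps\delta$. Hence $\delta\le w_b/\eps$, and the remaining claims follow.
\end{proof}

Let $K_t$ solve \eqref{flow} with reach at least $r$ and length at most $L_0$. The boundary moves into $\Omega$ with speed at most $1/r$. So for $t<t'\le t+1$,
\begin{equation}\label{onesided}
K_{t'}\subset K_t^{(t'-t)/r},\qquad |K_{t'}\setminus K_t|\le C(t'-t).
\end{equation}
This remains true if at some times $K_t$ is replaced by a subset. Thus $\dist(P,K_t)+t/r$ is nondecreasing in $t$. Comparison with a large circle keeps the curves bounded on bounded time intervals. Hence $K_t$ has a limit as $t$ increases to any finite time, and the enclosed areas converge. From \eqref{onesided} we also get
\begin{equation}\label{area}
|K_t\setminus K_{t'}|\le C(t'-t)\qquad\text{if }|\Omega_{t'}|\le|\Omega_t| .
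\end{equation}
The same bound holds for a hole, whose area decreases at the rate $2\pi$.

\begin{lemma}\label{cont}
Let $K^n_t$ be smooth solutions of \eqref{flow} with reach at least $r$. Suppose that $K^n_{s_n}\to K_*$, where $K_*$ is the closure of its interior. If $t_n\ge s_n$ and $t_n-s_n\to0$, then $K^n_{t_n}\to K_*$.
\end{lemma}

\begin{proof}
One inclusion follows from \eqref{onesided}. For the other, a closed disc in the interior of $K_*$ lies in $K^n_{s_n}$ for large $n$. By comparison with shrinking circles, its centre stays in $K^n_t$ for a definite time.
\end{proof}

\subsection{An interior chord-arc inequality}

For $P,P'\in\Gamma$, let $\ell(P,P')$ be their distance along $\Gamma$. Let $d(P,P')$ be the infimum of the lengths of paths that join them through $\Omega$.

Fix $\ell_0>0$ and a smooth, concave, nondecreasing function $h$ that equals $\ell$ on $[0,\ell_0/2]$ and is constant on $[\ell_0,\infty)$. Fix $k_0\ge2/\ell_0$ and put
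\[
f(\ell,t)=\frac{\arctan\big(k\,h(\ell)\big)}{k},\qquad k=k(t)=k_0+Bt,\qquad B=\frac{64\max|h''|}{\ell_0^2}.
\]
As a function of $\ell$, $f$ is nondecreasing, $1$-Lipschitz and strictly subadditive. The inequality that we shall carry through the singular times is
\begin{equation}\label{CA}
d(P,P')\ge f\big(\ell(P,P'),t\big)\qquad\text{for all }P,P'.
\end{equation}

\begin{lemma}\label{mono}
Along a smooth embedded solution of \eqref{flow} with $L>2\ell_0$, put $\mu(t)=\inf d/f$. Then $\min\{\mu,1\}$ is nondecreasing.
\end{lemma}

\begin{proof}
The ratio $d/f$ extends continuously to the diagonal with value $1$. If the lemma fails, there are a constant $\mu_0<1$ and a first time at which $Z=d-\mu_0f$ vanishes at a pair $P\ne P'$. There $Z$ has a spatial minimum and $Z_t\le0$.

By strict subadditivity, a shortest path from $P$ to $P'$ in $\overline\Omega$ meets $\Gamma$ only at its ends. So it is a segment. It is transversal to $\Gamma$ at both ends. Indeed, if it were tangent at $P$, then moving $P$ along $\Gamma$ would decrease $d$ at unit rate, while $\mu_0f$ changes at rate at most $\mu_0$. Hence $d$ is the Euclidean distance near this pair and time.

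Let the shorter arc run from $P$ to $P'$, and put $e=(P'-P)/d$. Primes on $f$ denote derivatives in $\ell$. The first order conditions give
\[
\langle e,T(P)\rangle=\langle e,T(P')\rangle=\mu_0f'=:\cos\alpha,\qquad 0<\alpha\le\pi/2 .
\]
As the segment lies in $\Omega$, we have $\langle e,N(P)\rangle=-\langle e,N(P')\rangle=\sin\alpha$. So the total curvature of the arc is $2\alpha$ modulo $2\pi$. If $\Omega$ is bounded it equals $2\alpha$ by the Gauss--Bonnet formula, and otherwise $\lambda=0$. In both cases
\[
\ell_t=-\int\kappa^2ds+\lambda\int\kappa\,ds\le-\frac{4\alpha^2}{\ell}+2\alpha\lambda .
\]
Moving both points so as to lengthen the arc, the second order condition gives
\[
-(\kappa(P)+\kappa(P'))\sin\alpha\ge4\mu_0f''.
\]
Also $d_t=(2\lambda-\kappa(P)-\kappa(P'))\sin\alpha$. Therefore
\[
Z_t\ge\mu_0\Big(4f''+\frac{4\alpha^2f'}{\ell}-f_t\Big)+2\lambda(\sin\alpha-\alpha\cos\alpha),
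\]
and the last term is nonnegative.

Put $\phi=(1+k^2h^2)^{-1}$. Then $f'=\phi h'$ and $f''=\phi h''-2\phi(1-\phi)h'^2/h$. Moreover $\alpha^2\ge2(1-\cos\alpha)\ge2(1-\phi)$ and $h\ge\ell h'$. It follows that
\[
\frac{Z_t}{\mu_0}\ge4\phi h''+\frac{B}{k^2}\Big(\arctan(kh)-\frac{kh}{1+k^2h^2}\Big).
\]
The bracket is positive. Where $h''\ne0$ we have $kh\ge k\ell_0/2\ge1$, so the bracket exceeds $1/4$, while $4\phi|h''|\le B/(4k^2)$. Thus $Z_t>0$, a contradiction.
\end{proof}

\begin{lemma}\label{reach}
Let $\Gamma=\partial K$ be a smooth Jordan curve.
\begin{enumerate}
\item[(a)] If \eqref{CA} holds, then $K$ has reach at least $1/(6k)$.
\item[(b)] If $K$ has reach at least $r$, then $\ell\le d+d^3/(3r^2)$ whenever $d\le r$, and \eqref{CA} holds if $k\ge2/r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose that an open disc of radius $\varrho<1/(6k)$ in $\Omega$ touches $\Gamma$ at two points. Both arcs between them lie outside the disc, so
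\[
\ell\ge2\varrho\arcsin\frac{d}{2\varrho}\ge d+\frac{d^3}{24\varrho^2}>d+k^2d^3 .
\]
On the other hand $kd<1/3$, while $f(1/k,t)=\pi/(4k)$. So \eqref{CA} forces $\ell<1/k$, and then $k\ell\le\tan(kd)\le kd+(kd)^3$. This is a contradiction.

(b) A shortest path in $\overline\Omega$ consists of points of $\Gamma$ and chords of length at most $d$. Suppose that a point of such a chord has distance $\delta$ from $K$. It lies at depth $\delta$ in a disc of radius $r$ contained in $\Omega$, so $d\ge2\sqrt{r\delta}$. Thus the path lies in $K^\eta$ with $\eta=d^2/(4r)$. Projecting it to $\Gamma$ gives the first claim. If $kd\ge\pi/2$, then \eqref{CA} is trivial. Otherwise $d<r$ and $k\ell\le kd+(kd)^3/3\le\tan(kd)$.
\end{proof}

\section{Global existence}

In this section $\ell_0=\sqrt A$, and $k_0$ is so large that $X_0$ satisfies \eqref{CA}. All outer curves will enclose an area of at least $A/2$. So $L>2\ell_0$, and we may take $\Lambda=\sqrt{2\pi/A}$.

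\subsection{Admissible sets and cuts}\label{rule}

We call a set $K$ of positive reach {\bf admissible} if it has the following properties.
\begin{itemize}
\item It has finitely many thin points. Its boundary is traced by one closed curve $X$ of finite length, which is smooth and simple away from these points.
\item Near a contact point, $K=\{u\le y\le v\}$ with analytic functions $u\not\equiv v$, and $X$ runs once through each graph.
\item Near a cusp, $K=\{x\ge0,\ u\le y\le v\}$ with $u,v\in C^1$ and $v-u=\beta x^m(1+o(1))$, where $\beta>0$ and $m\ge2$.
\end{itemize}
Such a set is the closure of its interior. For small $\eta$, the boundary of $K^\eta$ is the parallel curve of $X$ with a half circle inserted at each cusp. It is a $C^{1,1}$ Jordan curve. Since $\kappa$ is bounded above, $X$ has finite total curvature, and so corresponding arcs of the two curves differ in length by $O(\eta)$. We say that $K$ satisfies \eqref{CA} if that inequality holds for all thick points, with $\ell$ measured along $X$.

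\begin{lemma}\label{cut}
Let $K$ be admissible, with $\Omega$ bounded, and suppose that $K$ has a contact point. Then $K=K'\cup H$, where $K'$ and $H$ are admissible and meet only at a contact point $z$ of $K$. The point $z$ is a cusp of both sets. The set $H$ is compact and has no contact points. If $K$ satisfies \eqref{CA}, then so does $K'$.
\end{lemma}

\begin{proof}
The normal segment of length $2\eta$ through a contact point is a cross-cut of $K^\eta$. It divides $K^\eta$ into a bounded and an unbounded part. These cross-cuts are disjoint, so we can choose $z$ such that the bounded part contains no other contact point. Let $H$ and $K'$ be the corresponding parts of $K$. Their boundaries are the two loops into which $z$ divides $X$. The cusps at $z$ have finite order by analyticity. The tangent cones change only at $z$, where \eqref{tan} clearly holds with a smaller $r$. So both sets have positive reach.

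Let $\ell'$ be the distance along the boundary curve of $K'$. Consider a path from $P$ to $P'$ through the complement of $K'$. If it misses $H$, we use \eqref{CA} and $\ell'\le\ell$. Otherwise, after a small perturbation, its first and last points $P_1,P_2$ on $H$ are thick. Its length is then at least $f(\ell(P,P_1),t)+f(\ell(P_2,P'),t)$. Collapsing the loop $\partial H$ to $z$ does not increase distances along the curve, so
\[
\ell'(P,P')\le\ell(P,P_1)+\ell(P_2,P').
\]
Subadditivity finishes the proof.
\end{proof}

We construct the solution by repeating the following steps.
\begin{enumerate}
\item[1.] Run GAPF for as long as the curve is smooth and embedded. If this ends at a finite time $\omega$, call $\omega$ a {\bf collapse time}, and let $K_{\omega}$ be the limit of $K_t$ as $t\uparrow\omega$.
\item[2.] If $K_\omega$ has no contact point, restart GAPF from $K_{\omega+}=K_\omega$ and return to step 1.
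\item[3.] Otherwise write $K_\omega=K'\cup H$ as in Lemma \ref{cut}, and put $K_{\omega+}=K'$. Evolve $K'$ and the hole $H$ by the CSF until the hole disappears. Then return to step 1.
\end{enumerate}
The domain $D_t$ is $\Omega_t$ with the hole $H_t$ removed, if there is one. Between collapse times $K_t$ solves \eqref{flow}, and we shall have $|\Omega_t|=A+|H_t|\ge A$.

The rest of this section justifies these steps, by induction on the number of collapse times. Part of the induction is that \eqref{CA} holds at all times. By Lemma \ref{reach}, the reach of $K_t$ is then bounded below by some $r>0$ on each bounded time interval.

\subsection{Thin channels}

We consider either a smooth solution of \eqref{flow} or the sets $K_t$ constructed so far. We say that the flow lies in a {\bf cusp box} $Q$ during a time interval if $K_t$ is as in Lemma \ref{local}(c) at all times of the interval other than collapse times. We then have functions $a(t)$, $b(t)$, $u$, $v$ and $w$. Let $F(x,t)$ be the area of the part of $K_t\cap Q$ to the left of $x$. We claim that
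\begin{equation}\label{three}
a\text{ is nondecreasing},\qquad F_t\le-3\ \text{ and }\ w_t\ge w_{xx}-C\quad\text{for }x>b(t).
\end{equation}
At a leftmost point $N=(-1,0)$ and $\kappa\le0$, which gives the first claim. The part of the curve in $Q$ to the left of $x$ is a single arc. Its total curvature is $-\pi+\arctan v_x-\arctan u_x\le-3$, and this gives the second claim since $\lambda\ge0$. The third follows from \eqref{graph} and the bounds $v_{xx},-u_{xx}\le2/r$.

At a cut, $a$ can only jump up and $F$ can only jump down. The functions $u$ and $v$ are continuous across a cut over any interval where they exist before and after it. Indeed, the vertical slices there are connected, while $H$ meets $K'$ in only one point. Hence $u$ and $v$ solve \eqref{graph} across such times.

The next lemma says that a channel which closes at time $t_1$ was already narrow at time $t_0$, with a definite area behind the narrow place.

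\begin{lemma}\label{thin}
Let the flow lie in a cusp box during $[t_0,t_1)$, where $t_0$ is not a collapse time. Put $\sigma=t_1-t_0$, and let $K_{t_1}$ be the limit as $t\uparrow t_1$. Assume that
\begin{enumerate}
\item[(i)] $|K_t\setminus K_{t_1}|\le C_0\sigma$ for $t_0\le t<t_1$;
\item[(ii)] $K_{t_1}\cap Q$ has a point with abscissa $x_1\le\rho/2$, and its vertical slice over each $x\ge x_1$ has diameter at most $C_0((x-x_1)^2+\sigma)$.
\end{enumerate}
There are constants $M$ and $C$, depending only on $r$, $\Lambda$ and $C_0$, with the following property. If $\rho\le1/C$ and $\sigma\le\rho^2/C$, then $b(t)<x_1+M\sqrt\sigma$ on $[t_0,t_1)$, and there is a point $\xi$ with
\[
M\sqrt\sigma\le\xi-x_1\le(M+1)\sqrt\sigma,\qquad w(\xi,t_0)\le C\sigma,\qquad F(\xi,t_0)\ge3\sigma .
\]
\end{lemma}

By \eqref{tan}, condition (ii) holds if $K_{t_1}$ has a thin point in $Q$ with abscissa $x_1\le\rho/2$. The constant $C_0$ then depends only on $r$, since the tangent line at that point has slope at most $2\eps$.

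\begin{proof}
Suppose that $b=b(t)>x_1$. Since $a(t)\le x_1$, \eqref{cap} gives $b-x_1\le w_b/\eps$. The part of $K_t\cap Q$ over $(b,b+w_b)$ has area at least $w_b^2/2$. By (i) and (ii),
\[
\tfrac12w_b^2\le C_0\sigma+C_0w_b\big(4w_b^2/\eps^2+\sigma\big).
\]
As $w_b\le2\eps\rho$ and $\rho$ is small, we get $w_b\le C\sqrt\sigma$. This proves the bound for $b$.

Let $x_2=x_1+M\sqrt\sigma$, and let $\xi$ minimize $w(\cdot,t_0)$ on $I=[x_2,x_2+\sqrt\sigma]$. By \eqref{three} and the maximum principle,
\[
w(x,t)\ge w(\xi,t_0)\,e^{-\pi^2(t-t_0)/\sigma}\sin\frac{\pi(x-x_2)}{\sqrt\sigma}-C(t-t_0)\qquad\text{on }I\times[t_0,t_1).
\]
Let $t\uparrow t_1$ at the midpoint of $I$ and use (ii). This gives $w(\xi,t_0)\le C\sigma$. The bound for $F$ follows by integrating \eqref{three} in time.
\end{proof}

\subsection{Restarting the flow}

For the CSF, the flow from a singular Jordan curve is well understood \cite{Lauer}. We also need self-contacts, and we need to know that the outward force in GAPF does not close a cusp again at once.

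\begin{proposition}\label{restart}
Let $K$ be admissible. Take $\lambda=0$, or take $\lambda=2\pi/L$ if $\Omega$ is bounded and $K$ has no contact point. Then \eqref{flow} has a smooth embedded solution $K_t$ on some interval $(t_0,t_0+\delta]$ such that, as $t\downarrow t_0$, the sets, their lengths and their enclosed areas converge to those of $K$. If $A\le|\Omega|<\infty$ and $K$ satisfies \eqref{CA} at time $t_0$, then $K_t$ satisfies \eqref{CA}.
\end{proposition}

\begin{proof}
We translate time so that $t_0=0$.

\emph{Step 1. Approximation.} Let $\eta=\eta_n\to0$, and mollify the arc length parametrization of $\partial K^\eta$ at a scale much smaller than $\eta$. This gives smooth Jordan curves bounding sets $K^n\to K$. Their lengths tend to the length of $X$, and their curvatures are uniformly bounded above. They satisfy \eqref{ball} with a uniform radius: for neighbouring points this follows from the curvature bound, and for other pairs from the $C^1$ closeness to $\partial K^\eta$.

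Let $K^n_t$ be the flow from $K^n$, smooth and embedded on the maximal interval $[0,\omega^n)$. Apply Lemmas \ref{mono} and \ref{reach} with values of $\ell_0$ and $k_0$ adapted to $K$. They show that all $K^n_t$ have reach at least some $r>0$ for a time independent of $n$.

Choose a square $Q$ as in Lemma \ref{local} at each thin point of $K$, with $\rho$ to be fixed below. Cover the part of $\partial K$ outside the open half-size squares by finitely many rectangles as in Lemma \ref{local}(a). By Lemma \ref{cont} there is a small $\delta>0$ such that Lemma \ref{local} applies to $K^n_t$ in all these regions, for large $n$ and $t\le\delta$, $t<\omega^n$.

\emph{Step 2. No thin points appear.} Let $K_*$ be one of the following:
\begin{itemize}
\item the limit of $K^n_t$ as $t\uparrow\omega^n$, where $n$ is large and $\omega^n\le\delta$;
\item a limit of $K^n_{t_n}$, where $t_n\le\delta$ and $\liminf t_n>0$.
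\end{itemize}
We claim that $K_*$ has no thin point. Such a point would lie in one of the half-size squares.

In a square at a contact point we have $\lambda=0$. The width $w^n\ge0$ solves $w_t=(pw_x)_x$ with $\frac12\le p\le1$. For small $\delta$ the sets $K^n_t$ contain a fixed disc in the square, so $w^n$ is bounded below at one place. The Harnack inequality then shows that the width of $K_*$ is positive in the half-size square.

In a square at a cusp, apply Lemma \ref{thin} to $K^n_t$ with $t_0=0$ and $t_1=\omega^n$ or $t_1=t_n$. Condition (i) is \eqref{area}. Condition (ii) holds at the thin point. In the second case it holds for large $n$, because $\sigma=t_n$ is bounded below. We obtain a point $\xi>b(0)$ with
\[
w^n(\xi,0)\le C\sigma,\qquad F^n(\xi,0)\ge3\sigma,
\]
where $C$ does not depend on $\rho$. On the other hand, the width of $K$ lies between $\beta x^m/2$ and $2\beta x^m$ in $Q$ if $\rho$ is small. From the shape of $K^\eta$ we get, with absolute constants,
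\[
w^n(\xi,0)\ge c(\eta+\beta\xi_+^m),\qquad F^n(\xi,0)\le C\rho\,(\eta+\beta\xi_+^m).
\]
Hence $3\sigma\le C\rho\sigma$. We fix $\rho$ so small that this is impossible.

\emph{Step 3. The limit.} Suppose that $\omega^n\le\delta$. By Step 2, Lemma \ref{local}(a) and interior estimates, the curves converge smoothly to a Jordan curve as $t\uparrow\omega^n$. This contradicts maximality. So $\omega^n>\delta$ for large $n$.

Next let $K^n_{t_n}\to K_*$ with $\liminf t_n>0$. If $s_n\le t_n$ and $t_n-s_n\to0$, then any limit of $K^n_{s_n}$ has only thick boundary points. It is therefore the closure of its interior, and it equals $K_*$ by Lemma \ref{cont}. So Lemma \ref{local}(a) applies around $K_*$ on a time interval of fixed length ending at $t_n$. This bounds the curvature and its derivatives at time $t_n$. Thus a subsequence of the flows converges smoothly on compact subsets of $(0,\delta]$. The limit is embedded, since it is locally a single graph.

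Lemma \ref{cont} gives $K_t\to K$ as $t\downarrow0$. The enclosed area is constant or has derivative $-2\pi$, so it converges too. The length $L(t)$ is at most the length of $X$. It converges to that length by lower semicontinuity of the perimeter.

\emph{Step 4. The inequality \eqref{CA}.} We return to the function $f$ fixed at the start of this section. Consider a path outside $K^n$ that joins two points of $\partial K^n$. Adding pieces of length $O(\eta)$ turns it into a path through $\Omega$ between thick points of $K$. So $d\ge f(\ell,0)-O(\eta)$ on $\partial K^n$. For small $\ell$, Lemma \ref{reach}(b) gives $d/f\ge1-C\ell^2$ uniformly in $n$. Together these show that $\liminf\mu^n(0)\ge1$. By Lemma \ref{mono} and smooth convergence, $\mu(t)\ge1$ for $t>0$.
\end{proof}

\begin{corollary}\label{annulus}
After a cut at time $\omega$, the CSFs of $K'$ and $H$ bound a smooth annulus of area $A$ for $\omega<t<\omega+|H|/2\pi$. At the end of this interval the hole shrinks to a round point, and the outer curve is a smooth Jordan curve enclosing area $A$.
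\end{corollary}

\begin{proof}
Both flows start by Proposition \ref{restart}, and they continue by the theorems of Grayson \cite{Grayson} and Gage--Hamilton \cite{GH}. The enclosed areas are initially $A+|H|$ and $|H|$, and both decrease at the rate $2\pi$.

It remains to see that the curves are disjoint. In a square $Q$ at the cut point, $K'\subset\{x\ge0\}$ and $H\subset\{x\le0\}$. These inclusions persist for a short time by the first claim in \eqref{three}. Away from the cut point the two sets have positive distance. So their interiors stay disjoint for a short time. The strong maximum principle separates the curves, and the avoidance principle keeps them apart.
\end{proof}

\subsection{Cusps have finite order}

Suppose that the flow has been constructed on $[0,\omega)$, where $\omega<\infty$ is either a collapse time or the limit of an increasing sequence of collapse times. Let $K_\omega$ be the limit as $t\uparrow\omega$. It is connected and has reach at least $r$. Since $|\Omega_t|=A$ just before each collapse time, we have $|\Omega_\omega|=A$. So \eqref{area} applies when $t'$ is $\omega$ or a collapse time.

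\begin{proposition}\label{order}
Let $z$ be a cusp of $K_\omega$.
\begin{enumerate}
\item[(a)] Near $z$ we have $K_\omega=\{x\ge0,\ u\le y\le v\}$ with $v-u=\beta x^m+O(x^{m+1})$, for some $\beta>0$ and some integer $m\ge2$.
\item[(b)] If $t_*<\omega$ is a collapse time close to $\omega$, then $K_{t_*+}$ has no cusp close to $z$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $t$ close to $\omega$ the flow lies in a small cusp box $Q$ at $z$. By \eqref{tan}, $K_\omega\cap Q\subset\{x\ge0\}$, and so $a(t)\uparrow0$. Write $\tau=\omega-t$.

\emph{Step 1. The tip is far away on the parabolic scale.} We claim that for small $\tau$, and a fixed $M$,
\begin{equation}\label{tip}
a(t)\le-c\tau^{1/3},\qquad b(t)<a(t)+M\sqrt\tau,\qquad F(0,t)\ge2\tau .
\end{equation}
Lemma \ref{thin}, with $t_0=t$, $t_1=\omega$ and $x_1=0$, gives a point $\xi>b(t)$ with $0<\xi\le C\sqrt\tau$, $w(\xi,t)\le C\tau$ and $F(\xi,t)\ge3\tau$. Since $w_{xx}\le4/r$ and $w(\xi+\sqrt\tau,t)\ge0$, we have $w_x(\xi,t)\ge-C\sqrt\tau$. Using $w_{xx}\le4/r$ again,
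\[
w(x,t)\le C(\tau+x^2)\qquad\text{for }b(t)<x\le\xi .
\]
The part of $K_t\cap Q$ to the left of $b$ has area at most $Cw_b^2$. So $3\tau\le C(\sqrt\tau+|b|)^3$, and therefore $b\le-c\tau^{1/3}$. Also $F(0,t)\ge3\tau-C\tau^{3/2}$.

Finally, $w_b\le C(\tau+b^2)<|b|$. So the part of $K_t\cap Q$ over $(b,b+w_b)$ is disjoint from $K_\omega$. By \eqref{area}, $w_b^2\le C\tau$, and \eqref{cap} completes the proof of \eqref{tip}.

\emph{Step 2. Continuing the two graphs without the tip.} Put
\[
\tau_j=\theta2^{-j},\qquad t_j=\omega-\tau_j,\qquad R_j=-a(t_j),
\]
where $\theta\in[1,2]$ is chosen so that no $t_j$ is a collapse time. All indices below are large. The sequence $R_j$ is nonincreasing and tends to $0$, and $R_j\ge c2^{-j/3}$. In particular $R_j/j^2$ is much larger than $\sqrt{\tau_j}$.

We record one consequence of \eqref{onesided} and \eqref{tip}. If $i\le j$ and $R_{j+1}\le(1-i^{-2})R_i$, then the graphs at time $t_i$ extend well to the left of $-R_{j+1}$. Hence
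\begin{equation}\label{mass}
\tau_j\le F(0,t_{j+1})\le\int_{-R_{j+1}}^0w(x,t_i)\,dx+CR_{j+1}\tau_i .
\end{equation}

Define $u_j=u$ for $t\le t_j$. For $t_j\le t\le\omega$, let $u_j$ solve the same equation \eqref{graph} as $u$, with the same $\lambda(t)$, on the whole line. Its initial value is $u(\cdot,t_j)$ on $[-R_j+M\sqrt{\tau_j},\rho]$, extended by constants. Define $v_j$ from $v$ in the same way. Their slopes are at most $11\eps$.

Let $t_j\le t\le\omega$ and $-R_j+2M\sqrt{\tau_j}\le x\le R_j$. Put $R=(x+R_j)/(2M+2)$. For $t-R^2\le t'\le t_j$, \eqref{tip} gives
\[
b(t')<-R_j+M\sqrt{\tau_j}+MR\le x-R .
\]
So Lemma \ref{graphs}(a) applies at $(x,t)$. With $c_1=c_0/(2M+2)$ we obtain:
\begin{equation}\label{holo}
\begin{gathered}
u_j(\cdot,t)\text{ and }v_j(\cdot,t)\text{ are holomorphic and bounded by }1\\
\text{on the disc with centre }x\text{ and radius }c_1(x+R_j).
\end{gathered}
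\end{equation}

The functions $u_j$ and $u_{j+1}$ solve the same equation on $[-\frac34R_{j+1},\rho]\times[t_j,\omega]$, and they agree at time $t_j$. Since $R_{j+1}^2/\tau_j\ge c2^{j/3}$, Lemma \ref{graphs}(b) gives
\[
|u_{j+1}-u_j|\le\exp(-c2^{j/3})\qquad\text{for real }|x|\le R_{j+1}/2 .
\]
For $t\ge t_{j+1}$, \eqref{holo} and the two-constants theorem extend this bound, with a smaller $c$, to the complex disc of radius $c_1R_{j+1}/2$ about $0$. Put $c_2=c_1/4$ and note that $c_2R_{j+1}\ge2^{-j}$. Cauchy's estimates give, for all $\nu\ge0$,
\begin{equation}\label{tele}
\big|\partial_x^\nu(u_{j+1}-u_j)\big|\le\nu!\,2^{j\nu}\exp(-c2^{j/3})\qquad\text{for }|x|\le c_2R_{j+1},\ t\ge t_{j+1}.
\end{equation}
The same holds for $v_j$. Summing over $j$, we find constants $C_\nu$, independent of $j$, such that
\begin{equation}\label{derivs}
|\partial_x^\nu u_j|+|\partial_x^\nu v_j|\le C_\nu\qquad\text{for }|x|\le c_2R_j,\ t_j\le t\le\omega .
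\end{equation}
Put $G_j=(v_j-u_j)(\cdot,\omega)$, and let $\beta_{\nu,j}$ be its Taylor coefficients at $0$. By \eqref{tele} they have limits $\beta_\nu$ as $j\to\infty$, and
\begin{equation}\label{coef}
|\beta_{\nu,j}-\beta_\nu|\le\exp(-c2^{j/3})\qquad\text{for }\nu\le2^{j/4}.
\end{equation}

\emph{Step 3. Some $\beta_\nu$ is nonzero.} Suppose that all of them vanish. Use \eqref{coef} for $\nu\le2^{j/4}$, and use \eqref{holo} with Cauchy's estimates for larger $\nu$. On the disc of radius $c_1R_j/2$ about $0$ this gives
\[
|G_j|\le C\exp(-c2^{j/4}).
\]
Since $R_j\to0$ and $\prod(1-j^{-2})>0$, there are infinitely many $j$ with
\[
R_{j+1}\le(1-j^{-2})R_j .
\]
This selection is a form of Borel's growth lemma. Fix such a $j$.

We propagate the smallness of $G_j$ along the discs in \eqref{holo} with centres $x_i=-R_j+R_j(1-c_1/8)^i$. Suppose that $|G_j|\le\eta$ on the disc about $x_i$ with a quarter of the radius. By the three circles theorem, $|G_j|\le2\eta^{1/2}$ on the disc with half the radius, and that disc contains the next quarter disc. After $O(\log j)$ steps we have covered $[-R_{j+1},0]$. So on this interval
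\begin{equation}\label{small}
|G_j|\le C\exp\big(-c\,j^{-C}2^{j/4}\big)=o(\tau_j).
\end{equation}
On the other hand, \eqref{graph} and the slope bound give
\[
\frac d{dt}\int_{-R_{j+1}}^0(v_j-u_j)\,dx\ge-44\eps-3\Lambda R_{j+1}\ge-\frac14\qquad\text{for }t_j<t<\omega .
\]
Together with \eqref{mass} for $i=j$, this yields $\int_{-R_{j+1}}^0G_j\,dx\ge\tau_j/2$. That contradicts \eqref{small}.

\emph{Step 4. Proof of (a).} Let $m$ be the least index with $\beta_m\ne0$, and put $\beta=\beta_m$. By \eqref{derivs} and \eqref{graph}, the time derivatives of $u_j$ and $v_j$ are bounded for $|x|\le c_2R_j$. With \eqref{coef} and Taylor's formula we get, for these $x$,
\begin{equation}\label{expand}
w(x,t_j)=G_j(x)+O(\tau_j)=\beta x^m+O\big(|x|^{m+1}+\tau_j\big).
\end{equation}
For small $R>0$, let $j(R)$ be the largest $j$ with $c_2R_j\ge R$, and put $\sigma(R)=\tau_{j(R)}$. Take $j=j(R)$ and $i=j(R/c_2)$. Then $R_{j+1}<R/c_2\le c_2R_i$. So \eqref{mass} and \eqref{expand} give
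\[
\sigma(R)\le CR^{m+1}+CR\,\sigma(R/c_2).
\]
Thus $g(R)=\sigma(R)/R^{m+1}$ satisfies $g(R)\le C+\frac12g(R/c_2)$ for small $R$, and it is bounded. The inequality $R_{j+1}<R/c_2$ and \eqref{tip} also give $\sigma(R)\le CR^3$. Hence
\begin{equation}\label{sigma}
\sigma(R)\le C\min\{R^{m+1},R^3\}.
\end{equation}

Let $x>0$ be small and take $j=j(x)$. Since $b(t)<0$, the functions $u$ and $u_j$ solve the same equation on $(0,2x)\times[t_j,\omega]$, and so do $v$ and $v_j$. Lemma \ref{graphs}(b) and \eqref{sigma} give $|w(x,\omega)-G_j(x)|\le C\exp(-c/x)$. By \eqref{expand} and \eqref{sigma},
\[
w(x,\omega)=\beta x^m+O(x^{m+1}).
\]
Since $0\le w(x,\omega)\le Cx^2$ by \eqref{tan}, we have $\beta>0$ and $m\ge2$.

\emph{Step 5. Proof of (b).} Suppose that $K_{t_*+}$ has a cusp $z_*$ close to $z$. Its unit normals fill a half circle and satisfy $n_1\le\eps$. So its tangent half-line points almost in the positive $x$-direction. By \eqref{tan}, $z_*$ is the leftmost point of $K_{t_*+}\cap Q$. Its abscissa is therefore $a(t_*+)=-R$, and $R>0$ by \eqref{tip}. Moreover $R\to0$ as $t_*\to\omega$.

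Take $j=j(R)$. Then $R_j>R$, so $t_j<t_*$. The point $z_*$ is a thin point of the left limit $K_{t_*}$. Apply Lemma \ref{thin} on $[t_j,t_*)$ with $x_1=-R$. We get a point $\xi$ with
\[
-R\le\xi\le-R+C\sqrt{\tau_j},\qquad w(\xi,t_j)\le C\tau_j .
\]
By \eqref{sigma} we have $\xi\le-R/2$. Now \eqref{expand} and \eqref{sigma} give $\beta(R/2)^m\le CR^{m+1}$. This is false for small $R$.
\end{proof}

\subsection{Extending the flow}

\begin{lemma}\label{limit}
At a collapse time $\omega$, the set $K_\omega$ is admissible, has at least one thin point, and satisfies \eqref{CA}. The length $L(t)$ tends to the length of its boundary curve as $t\uparrow\omega$.
\end{lemma}

\begin{proof}
By Lemma \ref{local} and interior estimates, the curves converge smoothly near a thick point. Near a contact point each of the two graphs converges smoothly, and the limits are analytic by Lemma \ref{graphs}(a). Near a cusp Proposition \ref{order}(a) applies, and the two graphs converge smoothly over $x>0$. They are $C^1$ up to $x=0$ by the one-sided bounds on their second derivatives.

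Let $E$ be the set of contact points near which the two graphs coincide. It is open in $K_\omega$. A limit point of $E$ is not thick. By Proposition \ref{order}(a) it is not a cusp. So it is a contact point, and it belongs to $E$ by analyticity. Thus $E$ is also closed. As $K_\omega$ is connected and has interior points, $E$ is empty. It follows that the thin points are isolated, and so they are finite in number. There is at least one, since otherwise the flow would extend smoothly past $\omega$.

From $\kappa\le1/r$ and $\int\kappa\,ds=2\pi$ we get $\int|\kappa|\,ds\le2L_0/r$. In a cusp box at $z$, consider the arc to the left of a small $\xi>0$. Integrating
\[
1=\langle X-z,T\rangle_s-\kappa\langle X-z,N\rangle
\]
shows that its length is at most $C\xi$ for $t$ close to $\omega$. So no length concentrates at the cusps. The arc length parametrizations therefore converge to one closed curve that traces $\partial K_\omega$ as required, and the lengths converge.

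Finally, a path through $\Omega_\omega$ between thick points is approximated by paths through $\Omega_t$. So \eqref{CA} passes to the limit.
\end{proof}

Lemma \ref{mono} preserves \eqref{CA} while the outer curve is smooth. Lemmas \ref{limit} and \ref{cut} and Proposition \ref{restart} carry it across a collapse time. With Corollary \ref{annulus}, this completes the induction begun in Section \ref{rule}: every step of the construction can be carried out. Theorem \ref{first} follows from Lemma \ref{limit} and the bound $\kappa\le1/r$.

\begin{corollary}\label{noacc}
The collapse times have no finite accumulation point. Hence $D_t$ is defined for all $t\ge0$.
\end{corollary}

\begin{proof}
Suppose that collapse times $\omega_i$ increase to $\omega<\infty$. Each set $K_{\omega_i+}$ has a cusp $z_i$. In step 2 of the construction this is any thin point, and in step 3 it is the cut point. Along a subsequence, $z_i\to z\in\partial K_\omega$. The unit normals at $z_i$ fill a half circle, so the unit normals of $K_\omega$ at $z$ contain a half circle. Thus $z$ is a cusp of $K_\omega$. This contradicts Proposition \ref{order}(b).
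\end{proof}

\section{Convergence and the last singular time}

The singular times of $D_t$ are the collapse times and the times at which a hole disappears. By Corollary \ref{noacc} they form a locally finite set. Property (i) of Theorem \ref{main} holds by construction. The domains are continuous in $L^1$, and their area and length are continuous, by Lemma \ref{limit}, Proposition \ref{restart} and Corollary \ref{annulus}. At all other times
\begin{equation}\label{diss}
L'(t)=-\int_{\partial D_t}(\kappa-\bar\kappa)^2\,ds .
\end{equation}
This proves (ii).

For the rest we use the following theorem of Dittberner \cite{Dit}. Suppose that every subarc of a smooth embedded closed curve has total curvature at least $-\pi$. Then its GAPF stays smooth and embedded for all time, becomes convex in finite time, and converges smoothly and exponentially to a circle.

Call a nonsingular time $t$ {\bf good} if $D_t$ is a disc and $\int\kappa_-\,ds\le\pi$, where $\kappa_-=\max\{-\kappa,0\}$. Dittberner's theorem applies at a good time, so no singular time comes after it.

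\begin{lemma}\label{decay}
At every nonsingular time that is not good, $(L^2)'\le-8\pi^2$.
\end{lemma}

\begin{proof}
If $D_t$ is a disc, then $\bar\kappa>0$, and so $\int(\bar\kappa-\kappa)_+\,ds>\pi$. Since $\kappa-\bar\kappa$ has mean zero, $\int|\kappa-\bar\kappa|\,ds>2\pi$. If $D_t$ is an annulus, then $\bar\kappa=0$ and $\int|\kappa|\,ds\ge4\pi$. In both cases \eqref{diss} and the Cauchy--Schwarz inequality give
\[
(L^2)'\le-2\Big(\int|\kappa-\bar\kappa|\,ds\Big)^2\le-8\pi^2 .\qedhere
\]
\end{proof}

We can now finish the proof of Theorem \ref{main}. If there is no good time before $t$, then Lemma \ref{decay} and the isoperimetric inequality give
\[
4\pi A\le L(t)^2\le L_0^2-8\pi^2t .
\]
So a good time exists, and every singular time is at most $(L_0^2-4\pi A)/8\pi^2$. Being locally finite, the set of singular times is finite. Dittberner's theorem, applied at a good time, gives (iii). \qed

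\end{document}
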